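\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PIC}{\mathcal{C}_{\mathrm{PIC1}}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\VolB}{VolB}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{\bf Bi-Lipschitz control on the geometry\\ of PIC1 manifolds and their limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ricci flow is known to mollify any ball that has a lower PIC1 curvature bound and a lower volume bound, at the price of a H\"older distortion of distances. We show that in every dimension $n\geq 4$ this loss comes only from the choice of coordinates. Once it is pulled back along the vector field $-t(\Id+2t\Ric)^{-1}\nabla \Sc$, the flow stays uniformly equivalent to its initial metric.

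It follows that noncollapsed PIC1 limit spaces are locally bi-Lipschitz to Euclidean space at every point, singular or not. This improves the bi-H\"older theorems of Lai, Hochard and McLeod--Topping. We also prove Lipschitz stability and finiteness for closed manifolds with these bounds, and we show that a complete weakly PIC1 manifold with Euclidean volume growth is bi-Lipschitz diffeomorphic to $\R^n$.
\end{abstract}

\tableofcontents

\section{Statement of the main result}
\label{intro}

A ball with almost nonnegative Ricci curvature and almost Euclidean volume contains a concentric ball that is bi-H\"older homeomorphic to an open subset of $\R^n$. This was proved by Cheeger and Colding, who asked whether such charts can be made bi-Lipschitz \cite[Theorem 5.14, Remark 5.15]{CC}. A recent preprint \cite{OA} constructs a bi-Lipschitz chart around each \emph{regular} point of a noncollapsed $\mathrm{RCD}(K,n)$ space, on a neighbourhood that depends on the point. Singular points need not have charts of any kind, as the blow-down of the Eguchi--Hanson metric shows.

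Ricci flow reaches the singular points under suitable curvature conditions. The key idea, from Simon and Topping \cite{ST1}, is that a lower curvature bound and a lower volume bound persist locally and force the curvature to decay like $c_0/t$. Together with ideas of Hochard, this gave bi-H\"older charts at every point of a three-dimensional noncollapsed Ricci limit space \cite{ST2}. In dimension $n\geq4$ the role of the Ricci bound is played by a lower PIC1 bound. Building on Bamler, Cabezas-Rivas and Wilking \cite{BCW}, it was shown by Lai \cite{Lai}, Hochard \cite{Ho} and McLeod--Topping \cite{MT} that the resulting limit spaces are locally bi-H\"older to smooth manifolds. These homeomorphisms come from the identity map between two time slices of the flow. That map already fails to be bi-Lipschitz for the flow out of a two-dimensional cone.

In this paper we answer the bi-Lipschitz question for this class, at all points and with uniform constants. Recall that an algebraic curvature tensor lies in the cone $\PIC$, or is \emph{weakly PIC1}, if
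\begin{equation}
\label{pic}
R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\geq 0
\end{equation}
for all orthonormal four-frames and all $\lambda\in[0,1]$. The cone contains all $2$-nonnegative curvature operators and all tensors of nonnegative complex sectional curvature. It also contains tensors with a negative sectional curvature. We write $\I$ for the curvature tensor of the unit sphere, $\VolB_g(x,r)$ for the volume of $B_g(x,r)$, and $\omega_n$ for the volume of the Euclidean unit ball.

\begin{thm}[Main theorem]
\label{main}
Suppose that $(M^n,g_0)$ is a Riemannian manifold with $n\geq 4$, that $B_{g_0}(x_0,1)\subset\subset M$, and that
$$\VolB_{g_0}(x_0,1)\geq v_0>0\qquad\text{and}\qquad \Rm_{g_0}+\I\in\PIC\quad\text{on }B_{g_0}(x_0,1).$$
Then there exist $r_0>0$ and $L<\infty$, depending only on $n$ and $v_0$, and a smooth embedding $\Psi:B_{g_0}(x_0,r_0)\to\R^n$ with $\Psi(x_0)=0$, such that
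\begin{enumerate}
\item $L^{-1}d_{g_0}(x,y)\leq|\Psi(x)-\Psi(y)|\leq L\,d_{g_0}(x,y)$ for all $x,y\in B_{g_0}(x_0,r_0)$;
\item for each $r\leq r_0$, the image of $B_{g_0}(x_0,r)$ contains the Euclidean ball $B(0,r/L)$.
\end{enumerate}
\end{thm}

The constants are uniform, so the charts pass to limits.

\begin{cor}
\label{limits}
Let $(M_i^n,g_i,x_i)$, $n\geq4$, be complete, with $\Rm_{g_i}+\I\in\PIC$ and $\VolB_{g_i}(x_i,1)\geq v_0>0$. Let $(Y,d,y_0)$ be a pointed Gromov--Hausdorff limit of this sequence. Then every $y\in Y$ has an open neighbourhood that is bi-Lipschitz homeomorphic to a Euclidean ball. The radius of the ball and the bi-Lipschitz constant depend only on $n$, $v_0$ and an upper bound for $d(y,y_0)$.
\end{cor}

When the volume bound holds at every point, the conclusion is global.

\begin{thm}
\label{global}
Given $n\geq 4$ and $v_0>0$, let $\mathcal M$ be the class of complete $n$-manifolds $(M,g_0)$ with $\Rm_{g_0}+\I\in\PIC$ and $\VolB_{g_0}(x,1)\geq v_0$ for all $x\in M$. There exists $L=L(n,v_0)$ with the following properties.
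\begin{enumerate}
\item Each $(M,g_0)\in\mathcal M$ carries a smooth metric $\tilde g$ with
$$L^{-2}g_0\leq\tilde g\leq L^2g_0,\qquad \inj_{\tilde g}\geq L^{-1},\qquad |\nabla^k\Rm|_{\tilde g}\leq C(k,n,v_0).$$
\item For each $D$ there is a finite list of closed Riemannian manifolds such that every member of $\mathcal M$ of diameter at most $D$ is $2L$-bi-Lipschitz diffeomorphic to one on the list.
\item If closed manifolds $M_i\in\mathcal M$ converge in the Gromov--Hausdorff sense to a compact space $Y$, then $Y$ is $2L$-bi-Lipschitz homeomorphic to a smooth Riemannian manifold. For large $i$ there are $4L^2$-bi-Lipschitz homeomorphisms $M_i\to Y$ that are $\varepsilon_i$-Gromov--Hausdorff approximations, with $\varepsilon_i\to0$.
\end{enumerate}
\end{thm}

Part 3 is the PIC1 counterpart of the bi-Lipschitz stability theorem that Perelman claimed, but did not publish, for lower sectional curvature bounds; see \cite{KLP}. Here there is no sectional bound, so Alexandrov geometry is not available.

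He and Lee \cite{HL} proved that a complete weakly PIC1 manifold with Euclidean volume growth is diffeomorphic to $\R^n$. We can choose the diffeomorphism so that it respects distances.

\begin{thm}
\label{euclid}
Suppose that $(M^n,g_0)$, $n\geq4$, is complete and weakly PIC1, with
$$v:=\lim_{r\to\infty}\frac{\VolB_{g_0}(x,r)}{\omega_nr^n}\geq v_0>0 .$$
Then there is a diffeomorphism $M\to\R^n$ that is $e^{C(1-v)}$-bi-Lipschitz, where $C=C(n,v_0)$.
\end{thm}

\begin{rmk}
The linear dependence on $1-v$ is optimal. An $L$-bi-Lipschitz homeomorphism onto $\R^n$ forces $v\geq L^{-2n}$, and hence $\log L\geq(1-v)/(2n)$.
\end{rmk}

All of these results come from one estimate for Ricci flow. We write $\Ric_2\geq-K$ if $\sec(e_0,e_1)+\sec(e_0,e_2)\geq-K$ for all orthonormal $e_0,e_1,e_2$. Setting $\lambda=0$ in \eqref{pic} shows that $\Rm+\I\in\PIC$ implies $\Ric_2\geq-2$. This in turn implies $\Ric\geq-(n-1)$. We regard $\Ric$ as an endomorphism, and define
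\begin{equation}
\label{Xdef}
X:=-t\,(\Id+2t\Ric)^{-1}\nabla\Sc .
\end{equation}
Let $\Phi_t$ be the flow of the time-dependent vector field $X$, with $\Phi_0$ the identity.

\begin{thm}
\label{gauge}
Suppose that $(M^n,g(t))$, $n\geq4$, is a Ricci flow for $t\in[0,T]$, and that $p\in M$ satisfies $B_{g(0)}(p,5)\subset\subset M$. Suppose that on this ball, for all $t\in(0,T]$,
\begin{equation}
\label{hyp}
\Ric_2\geq-2,\qquad |\Rm|_{g(t)}\leq\frac{c_0}{t},\qquad \inj_{g(t)}\geq\sqrt{t/c_0}.
\end{equation}
Set $v:=\inf_{0<r\leq1}\VolB_{g(0)}(p,r)/(\omega_nr^n)\in(0,1]$. Then there exist $\hat T>0$ and $C<\infty$, depending only on $n$ and $c_0$, such that $\Phi_t(p)$ is defined for all $t\leq\min\{T,\hat T\}$, and at the point $p$ we have
$$e^{-2C(1-v+t)}\,g(0)\ \leq\ \Phi_t^*g(t)\ \leq\ e^{2C(1-v+t)}\,g(0).$$
\end{thm}

\begin{rmk}
The proof of Lemma \ref{initial} needs at least three directions orthogonal to a geodesic. In dimension three, $\Ric_2$ is the Ricci curvature and that proof does not apply. We make no claim about that case.
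\end{rmk}

Throughout, manifolds are connected and without boundary, and Ricci flows are smooth up to $t=0$.

\section{Ingredients in the proof of the main theorem \ref{main}}
\label{ingredients}

We first record the existence theory that we need. We then state three lemmas and deduce Theorem \ref{gauge} from them.

\begin{thm}[\cite{Lai,Ho,HL}]
\label{exist}
Given $n\geq4$ and $v_0>0$, there exist $T>0$ and $c_0\geq1$ with the following properties.
\begin{enumerate}
\item[(a)] Suppose that $B_{g_0}(x_0,10)\subset\subset M^n$, that $\Rm_{g_0}+\I\in\PIC$ on this ball, and that $\VolB_{g_0}(x,1)\geq v_0$ for all $x\in B_{g_0}(x_0,9)$. Then there is a Ricci flow $g(t)$ on $B_{g_0}(x_0,8)$, $t\in[0,T]$, with $g(0)=g_0$, such that on $B_{g_0}(x_0,7)$
\begin{equation}
\label{existest}
\Rm_{g(t)}+c_0\I\in\PIC,\qquad|\Rm|_{g(t)}\leq c_0/t,\qquad\inj_{g(t)}\geq\sqrt{t/c_0}.
\end{equation}
\item[(b)] If $g_0$ is complete and these curvature and volume hypotheses hold everywhere, then there is a complete flow on $M\times[0,T]$ that starts at $g_0$ and satisfies \eqref{existest}.
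\item[(c)] If moreover $g_0$ is weakly PIC1 and $\VolB_{g_0}(x,r)\geq v_0r^n$ for all $x$ and $r$, then such a flow exists for all $t\geq0$ and is weakly PIC1.
\end{enumerate}
\end{thm}

The flows in (a) and (b), with their curvature bounds, are constructed in \cite{Lai}. The injectivity radius bound follows from the volume estimate \cite[Lemma 2.3]{ST1}, which holds in every dimension, together with Bishop--Gromov and \cite{CGT}. Part (c) is obtained by applying (b) to blow-downs of $g_0$ and passing to a limit; see \cite{HL}. If we rescale parabolically, multiplying lengths by $\sqrt{c_0}$, then \eqref{existest} implies \eqref{hyp}.

The vector field $X$ is suggested by expanding gradient solitons. Such a soliton carries a function $u$ with $\nabla^2u=2g+4t\Ric$, and at a critical point of $u$ one finds $\nabla X=\Ric$. There the motion along $X$ exactly undoes the shrinking of the metric. Near a given point $p$, a general flow resembles a soliton at most scales, with $u$ the heat flow of the squared distance from $p$. We must show that the errors are summable over \emph{all} scales, and that the trajectory of $X$ from $p$ stays close to a critical point of $u$.

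For the rest of this section, and in Sections \ref{scale}, \ref{centre}, \ref{L1} and \ref{hessian}, we work in the setting of Theorem \ref{gauge}. We write $B_t$ for $g(t)$-balls, $dV_t$ for the volume measure of $g(t)$, and $d:=d_{g(0)}(p,\cdot)$. Unless we say otherwise, constants depend only on $n$ and $c_0$. All times lie in $[0,\min\{T,\hat T\}]$, and we reduce $\hat T\in(0,1]$ finitely many times.

Call a function $f\in C_c^\infty(B_0(p,3))$ \emph{admissible} if $|f|\leq10$ and $df(p)=0$. Fix a smooth compact domain containing $B_0(p,4)$. Given an admissible $f$, let $u$ solve $\partial_tu=\Delta_{g(t)}u$ on this domain, with zero boundary values and $u(\cdot,0)=f$. Then $u$ is smooth and $|u|\leq10$. We measure the failure of the soliton equation by
\begin{equation}
\label{hdef}
h:=\nabla^2u-2g-4t\Ric,\qquad H:=|h|+\sqrt t\,|\nabla h|+t|\nabla^2h| .
\end{equation}
Fix a smooth nonincreasing function $\zeta:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and put $\chi:=\zeta^{14}$. The initial error at scale $r$ is
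$$m_f(r):=r^{-n}\int\chi(d)\,e^{-d/r}\,|\nabla^2f-2g(0)|\,dV_0 .$$

The first lemma concerns only the initial metric. Under a Ricci bound, the drop in volume ratio controls the \emph{square} of the error. A bound on $\Ric_2$ gives control of its first power.

\begin{lemma}[Summable initial error]
\label{initial}
For each $\tau\in(0,1]$ there is an admissible $f$ with
$$\int_0^{\sqrt\tau}m_f(r)\,\frac{dr}{r}\leq C(1-v+\tau).$$
\end{lemma}

The second lemma carries this error forward in time. A crude estimate from $|\Rm|\leq c_0/t$ would allow growth by a power of the ratio of two times, which is useless as the earlier time tends to zero. The lower curvature bound rules this out.

\begin{lemma}[Persistence of the error bound]
\label{persist}
For each $A\geq1$ there exist $\hat T>0$ and $C<\infty$, depending also on $A$, such that for every admissible $f$ we have
$$H(x,t)\leq C\big(m_f(\sqrt t)+t\big)\qquad\text{whenever }t>0\text{ and }d(x)\leq A\sqrt t .$$
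\end{lemma}

The third lemma explains the choice \eqref{Xdef}.

\begin{lemma}[Following the centre]
\label{follow}
The trajectory $x(t):=\Phi_t(p)$ is defined for $t\leq\min\{T,\hat T\}$, and $d(x(t))\leq A\sqrt t$ with $A=A(n,c_0)$. For every admissible $f$, and every $\tau$ in this time interval,
$$\int_0^\tau|\nabla X-\Ric|(x(t),t)\,dt\leq C\int_0^\tau H(x(t),t)\,\frac{dt}{t}.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{gauge}, assuming the lemmas]
Fix $\tau$. Take $f$ from Lemma \ref{initial} and $A$ from Lemma \ref{follow}. Lemmas \ref{follow} and \ref{persist} give
$$\int_0^\tau|\nabla X-\Ric|(x(t),t)\,dt\leq C\int_0^\tau\big(m_f(\sqrt t)+t\big)\frac{dt}t\leq C(1-v+\tau).$$
We have $\partial_t\,\Phi_t^*g(t)=\Phi_t^*(\mathcal L_Xg-2\Ric)$. Hence, for every nonzero $w\in T_pM$,
$$\Big|\frac{d}{dt}\log|d\Phi_t(w)|_{g(t)}\Big|\leq|\nabla X-\Ric|(x(t),t).$$
Integrating this over $[0,\tau]$ proves the theorem.
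\end{proof}

Several parts of this scheme have precedents. The heat flow of the squared distance is used in \cite{DSS,CLP} to find soliton potentials for PIC1 flows coming out of cones. The fact that the evolution of the volume measure cancels a potential equal to the scalar curvature is central to \cite{BCW}. The field $X$ resembles the minimiser $-\frac12\Ric^{-1}\nabla\Sc$ of Hamilton's trace Harnack expression \cite{Ha}, although no Harnack inequality is used here. To our knowledge, the new points are the field \eqref{Xdef}, the cancellation in Lemma \ref{follow}, and their combination with a first-power estimate over all scales.

\section{The geometry at scale $\sqrt t$}
\label{scale}

The shrinking balls corollary \cite[Corollary 3.3]{ST1} states the following. If $B_0(x,r)\subset\subset M$ and $|\Rm|\leq c_0/t$ on this ball, then $B_t(x,r-\beta\sqrt{c_0t})\subset B_0(x,r)$, where $\beta=\beta(n)$. For small $\hat T$ we therefore have
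\begin{equation}
\label{shrink}
B_t(x,r)\subset B_0(x,r+C\sqrt t)\qquad\text{for }x\in B_0(p,4)\text{ and }r\leq\tfrac12 .
\end{equation}
Shi's local estimates then give $|\nabla^k\Rm|\leq C_kt^{-1-k/2}$ on $B_0(p,4)$.

Combining this with the injectivity radius bound, we find $\sigma=\sigma(n,c_0)\in(0,1)$ with the following property. For $x\in B_0(p,4)$, take $g(t)$-normal coordinates on $B_t(x,4\sigma\sqrt t)$ and rescale parabolically so that $t$ becomes $1$. In these coordinates the metrics $g(s)$, $s\in[t/4,t]$, are uniformly equivalent to the Euclidean metric, and all their derivatives are bounded. So interior estimates for linear parabolic equations hold at scale $\sqrt t$ with uniform constants. In particular $|u|\leq10$ gives $|\nabla^2u|\leq C/t$, and thus
\begin{equation}
\label{crude}
|h|\leq C/t\qquad\text{on }B_0(p,3).
\end{equation}

Put $P:=\Id+2t\Ric$. Since $\Ric\geq-(n-1)$, we may assume that $P\geq\frac12$. Hence on $B_0(p,4)$ we have
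\begin{equation}
\label{Xbounds}
|\nabla^kP^{-1}|\leq C_kt^{-k/2},\qquad|\nabla^kX|\leq C_kt^{-(k+1)/2}.
\end{equation}

We shall also need smooth versions of $d$.

\begin{lemma}[Regularised distance]
\label{regdist}
There is a constant $C_1$ such that for each $s>0$ there is a smooth function $\rho_s$ on $B_0(p,3)$ with
$$d+C_1\sqrt s\leq\rho_s\leq d+2C_1\sqrt s,$$
and with $|\nabla\rho_s|+\sqrt s\,|\nabla^2\rho_s|\leq C$ with respect to $g(t)$ for every $t\in[s/4,s]$. In particular, $\rho_{s/4}\leq\rho_s$.
\end{lemma}

\begin{proof}
Choose a maximal set of points $x_j\in B_0(p,3)$ whose mutual $g(s)$-distances are at least $\sigma\sqrt s$. The functions $\zeta\big(d_{g(s)}(x_j,\cdot)/(\sigma\sqrt s)\big)$ are smooth, their supports have bounded overlap, and their sum is at least $1$ on $B_0(p,3)$. Dividing by the sum gives a partition of unity $\psi_j$. It satisfies $\sqrt s\,|\nabla\psi_j|+s|\nabla^2\psi_j|\leq C$ with respect to each $g(t)$, $t\in[s/4,s]$.

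By \eqref{shrink}, we have $|d-d(x_j)|\leq C_2\sqrt s$ on the support of $\psi_j$. So $\rho:=\sum_jd(x_j)\psi_j$ satisfies $|\rho-d|\leq C_2\sqrt s$. For $k=1,2$ we have $\sum_j\nabla^k\psi_j=0$, and therefore $\nabla^k\rho=\sum_j(d(x_j)-d)\nabla^k\psi_j$. This gives the derivative bounds. We take $\rho_s:=\rho+3C_2\sqrt s$ and $C_1:=2C_2$.
\end{proof}

\section{Following the centre -- proof of Lemma \ref{follow}}
\label{centre}

The field $X$ is smooth up to $t=0$, so the trajectory exists for as long as it remains in $B_0(p,4)$. While it does, \eqref{Xbounds} shows that its restriction to $[t/4,t]$ has $g(t)$-length at most $C\sqrt t$. By \eqref{shrink}, the $g(0)$-distance from $x(t/4)$ to $x(t)$ is then at most $C\sqrt t$. Summing over the times $4^{-k}t$ gives $d(x(t))\leq A\sqrt t$. For small $\hat T$, the trajectory therefore never leaves $B_0(p,1)$.

Now fix an admissible $f$. We use the definition $\nabla^2u=2P+h$, the contracted Bianchi identity and the Bochner formula. They give
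\begin{equation}
\label{basic}
\Div\nabla^2u=2t\nabla\Sc+\Div h,\qquad \nabla\Delta u=\Div\nabla^2u-\Ric(\nabla u).
\end{equation}

\medskip
{\bf Step One: the gradient of $u$ stays small along the trajectory.}
Put $y(t):=|\nabla u|(x(t),t)$, so that $y(0)=0$. The heat equation, the Ricci flow equation and the second identity in \eqref{basic} give
\begin{align*}
\frac12\frac{d}{dt}y^2&=\Ric(\nabla u,\nabla u)+\langle\nabla\Delta u,\nabla u\rangle+\nabla^2u(X,\nabla u)\\
&=\big\langle\Div\nabla^2u+\nabla^2u(X),\nabla u\big\rangle .
\end{align*}
By \eqref{Xdef} we have $\nabla^2u(X)=2PX+h(X)=-2t\nabla\Sc+h(X)$. The curvature term here cancels the one in the first identity of \eqref{basic}, and we are left with
$$\frac12\frac{d}{dt}y^2=\big\langle\Div h+h(X),\nabla u\big\rangle .$$
Write $H(s):=H(x(s),s)$. Using $|X|\leq C/\sqrt t$, we obtain
\begin{equation}
\label{ybound}
y(t)\leq C\int_0^tH(s)\,\frac{ds}{\sqrt s}.
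\end{equation}

\medskip
{\bf Step Two: the distortion is bounded by $y$ and $H$.}
Taking the trace of \eqref{hdef} gives $\nabla\Delta u=4t\nabla\Sc+\nabla\tr h$. Comparing this with \eqref{basic}, we find that
$$2t\nabla\Sc=-\Ric(\nabla u)+Z,\qquad\text{where }Z:=\Div h-\nabla\tr h .$$
Thus $X=\frac12P^{-1}\Ric(\nabla u)-\frac12P^{-1}Z$. We differentiate this, using $\nabla^2u=2P+h$ and the fact that $P$ commutes with $\Ric$. For any vector $e$ we get
$$\nabla_eX-\Ric(e)=\tfrac12\big(\nabla_e(P^{-1}\Ric)\big)(\nabla u)+\tfrac12P^{-1}\Ric(h(e))-\tfrac12\nabla_e(P^{-1}Z).$$
By \eqref{Xbounds} and Shi's estimates, along the trajectory we have
$$|\nabla X-\Ric|\leq C\big(t^{-3/2}y(t)+t^{-1}H(t)\big).$$
Finally, \eqref{ybound} and Fubini's theorem give
$$\int_0^\tau t^{-3/2}y(t)\,dt\leq C\int_0^\tau\frac{H(s)}{\sqrt s}\int_s^\infty t^{-3/2}\,dt\,ds=2C\int_0^\tau H(s)\,\frac{ds}{s}.$$
This completes the proof. \qed

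\section{A local $L^1$ estimate -- proof of Lemma \ref{persist}}
\label{L1}

Let $\Delta_L$ be the Lichnerowicz Laplacian. Under Ricci flow, both $\Ric$ and the Hessian of any solution of the heat equation solve $(\partial_t-\Delta_L)\,\cdot=0$; see \cite[Chapter 2]{CLN}. Since $\Delta_Lg=0$, the tensor $g+2t\Ric$ solves the same equation. Therefore
\begin{equation}
\label{lich}
\partial_th=\Delta_Lh,\qquad(\partial_t-\Delta)|h|^2=-2|\nabla h|^2+4\Rm(h,h).
\end{equation}
Here $\Rm(h,h)=2\sum_{i<j}K_{ij}h_ih_j$, where the $h_i$ are the eigenvalues of $h$ and the $K_{ij}$ are the sectional curvatures in an orthonormal eigenbasis.

Estimates of this reaction term by the scalar curvature go back to Anderson and Chow \cite{AC} in dimension three; see also \cite{DSS,CLP} for PIC1 flows. We include a proof of the version that we need.

\begin{lemma}
\label{algebra}
If $n\geq4$ and $\Ric_2\geq-2$, then $2\Rm(h,h)\leq(\Sc+2n(n-1))|h|^2$.
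\end{lemma}

\begin{proof}
Put $w_{ij}:=|h|^2-2h_ih_j\in[0,2|h|^2]$ and $K'_{ij}:=K_{ij}+1$. Then
$$\Sc|h|^2-2\Rm(h,h)=2\sum_{i<j}K_{ij}w_{ij}\geq2\sum_{i<j}K'_{ij}w_{ij}-2n(n-1)|h|^2 .$$
So it suffices to show that $\sum_{i<j}K'_{ij}w_{ij}\geq0$. For distinct $i,j,k$ we have
$$w_{ik}+w_{jk}-w_{ij}\geq(h_i+h_j-h_k)^2\geq0\qquad\text{and}\qquad K'_{ij}+K'_{ik}\geq0 .$$
Call a pair $\{i,j\}$ negative if $K'_{ij}<0$. By the second inequality, distinct negative pairs are disjoint. Moreover, if $\{i,j\}$ is negative, then $K'_{ik},K'_{jk}\geq|K'_{ij}|$ for all $k\neq i,j$. By the first inequality,
$$|K'_{ij}|w_{ij}\leq\frac1{n-2}\sum_{k\neq i,j}\big(K'_{ik}w_{ik}+K'_{jk}w_{jk}\big).$$
Sum this over all negative pairs. Only nonnegative pairs appear on the right, each at most twice. Since $2/(n-2)\leq1$, the lemma follows.
\end{proof}

For $\varepsilon\in(0,1)$ put $q:=(|h|^2+\varepsilon)^{1/2}$. We have $\Sc+2n(n-1)\geq0$ and $|\nabla|h|^2|\leq2|h||\nabla h|$. So \eqref{lich} and Lemma \ref{algebra} give
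$$(\partial_t-\Delta)q\leq(\Sc+2n(n-1))\,q .$$
The volume measure evolves by $\partial_t\,dV_t=-\Sc\,dV_t$. Hence every smooth time-independent function $\phi\geq0$ with compact support in $B_0(p,3)$ satisfies
\begin{equation}
\label{mass}
\frac{d}{ds}\int\phi\,q\,dV_s\leq\int(\Delta\phi+C\phi)\,q\,dV_s .
\end{equation}

Now fix $t>0$ and $s_0\in[t/2,t]$. Put $r:=\sqrt t$ and $s_k:=4^{-k}s_0$, and define
$$G(\rho):=\chi(\rho)e^{-\rho/r},\qquad\phi_k:=G(\rho_{s_k}),$$
with $\rho_{s_k}$ from Lemma \ref{regdist}. Since $G$ is nonincreasing, we have $\phi_k\leq\phi_{k+1}\leq G(d)$. In particular, each $\phi_k$ is supported in $\{d\leq2\}$.

We use $\phi_k$ for times $s\in[s_{k+1},s_k]$. At such times $\sqrt s\leq r\leq1$, so Lemma \ref{regdist} gives
$$|\Delta\phi_k|\leq\frac{C}{r\sqrt s}\,\phi_k+\frac{C}{\sqrt s}\,\big(\zeta^{12}e^{-\rho/r}\mathbf 1_{[1,2]}\big)\big|_{\rho=\rho_{s_k}} .$$
Separating the cases $\zeta\geq s^{1/8}$ and $\zeta<s^{1/8}$, we see that $\zeta^{12}\leq s^{-1/4}\zeta^{14}+s^{3/2}$. Therefore
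$$|\Delta\phi_k|\leq C\Big(\frac1{r\sqrt s}+s^{-3/4}\Big)\phi_k+Cs\,e^{-1/r}.$$
By \eqref{crude} we have $q\leq C/s$ on $B_0(p,3)$. The $g(s)$-volume of this ball is at most $C$, by Bishop--Gromov at time $0$ and the lower bound on $\Sc$.

Define $I(s):=\int\phi_k\,q\,dV_s$ for $s\in(s_{k+1},s_k]$. On each of these intervals, \eqref{mass} now gives
$$I'(s)\leq C\Big(\frac1{r\sqrt s}+s^{-3/4}\Big)I(s)+Ce^{-1/r}.$$
The integral over $(0,r^2)$ of the coefficient of $I$ is bounded by a constant. As $s$ increases, the jumps of $I$ are downwards, because $\phi_k\leq\phi_{k+1}$. Smoothness at time $0$ gives $\limsup_{s\downarrow0}I(s)\leq\int G(d)\,q\,dV_0$. We apply Gronwall's inequality and then let $\varepsilon\downarrow0$. Since $h=\nabla^2f-2g(0)$ at time $0$, the result is
\begin{equation}
\label{L1bound}
\int\phi_0\,|h|\,dV_{s_0}\leq Cr^nm_f(r)+Ce^{-1/r}\leq Cr^n\big(m_f(r)+r^2\big).
\end{equation}

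Suppose that $d(x)\leq Ar$. By \eqref{shrink}, the ball $U:=B_t(x,4\sigma r)$ lies in $B_0(p,(A+C)r)$. If $\hat T$ is small in terms of $A$, then $\rho_{s_0}\leq(A+C)r\leq1$ on $U$, and so $\phi_0\geq e^{-A-C}$ there. Interior estimates for the linear system $\partial_th=\Delta_Lh$ on $U\times[t/2,t]$ give
$$H(x,t)\leq Cr^{-n}\sup_{s_0\in[t/2,t]}\int_U|h|\,dV_{s_0}.$$
Together with \eqref{L1bound}, this proves the lemma. \qed

\section{Proof of the main theorem \ref{main} and its consequences}
\label{proofs}

On any open set where it is defined, $\Phi_t$ is an injective local diffeomorphism, because it is the flow of a smooth vector field. Suppose that it is defined on all of $M$ and that $\Phi_t^*g(t)$ is complete. Then it is also a covering map, and hence a diffeomorphism.

\begin{proof}[Proof of Theorem \ref{main}]
By Bishop--Gromov there is $v_1=v_1(n,v_0)>0$ such that $\VolB_{g_0}(x,r)\geq v_1r^n$ for all $x\in B_{g_0}(x_0,\frac14)$ and $r\leq\frac14$. After multiplying lengths by $40$, we may apply Theorem \ref{exist}(a). After multiplying lengths by a further $\sqrt{c_0}$, the hypotheses of Theorem \ref{gauge} hold at every $p\in B_0(x_0,1)$. It suffices to prove the theorem at this scale.

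Put $\tau:=\min\{T,\hat T\}$, which depends only on $n$ and $v_0$. Define
$$\Psi:=\big(\exp^{g(\tau)}_{\Phi_\tau(x_0)}\big)^{-1}\circ\Phi_\tau,$$
where we identify the tangent space isometrically with $\R^n$. By Theorem \ref{gauge} and the bounds on $g(\tau)$, there exist $r_1\in(0,\frac12)$ and $L\geq2$, depending only on $n$ and $v_0$, such that $\Psi$ is a smooth embedding of $B_0(x_0,r_1)$ with
$$L^{-1}|w|\leq|d\Psi(w)|\leq L|w|\qquad\text{for all tangent vectors }w.$$
Lifting straight segments from the origin shows that $\Psi(B_0(x_0,r))\supset B(0,r/L)$ for all $r\leq r_1$.

Let $r_0:=r_1/L^2$ and $x,y\in B_0(x_0,r_0)$. A minimising geodesic from $x$ to $y$ lies in $B_0(x_0,r_1)$, so $|\Psi(x)-\Psi(y)|\leq L\,d_{g_0}(x,y)$. In particular, $\Psi(x)$ and $\Psi(y)$ lie in $B(0,r_1/L)$, and so does the segment between them. The preimage of this segment joins $x$ to $y$ and has length at most $L|\Psi(x)-\Psi(y)|$.
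\end{proof}

\begin{proof}[Proof of Corollary \ref{limits}]
Choose $y_i\in M_i$ converging to $y$. By Bishop--Gromov, $\VolB_{g_i}(y_i,1)$ has a positive lower bound that depends only on $n$, $v_0$ and an upper bound for $d(y,y_0)$. Let $\Psi_i$ be the charts of Theorem \ref{main} centred at $y_i$. By Arzel\`a--Ascoli, a subsequence converges to an $L$-bi-Lipschitz map $\Psi:B(y,r_0)\to\R^n$. Conclusion 2 of that theorem, with $r=r_0/2$, passes to the limit by compactness. So the image of $\Psi$ contains $B(0,r_0/(2L))$. The preimage of this ball is the required neighbourhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Take the flow of Theorem \ref{exist}(b) and rescale it so that \eqref{hyp} holds. Theorem \ref{gauge} then applies at every point. With $\tau:=\min\{T,\hat T\}$, the metric $\Phi_\tau^*g(\tau)$ is uniformly equivalent to $g(0)$. Hence it is complete, and isometric to $g(\tau)$. Scaling back gives part 1.

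If the diameter is at most $D$, then the metrics $\tilde g$ form a precompact family in the smooth Cheeger--Gromov topology. This gives part 2.

For part 3, take any subsequence. After passing to a further subsequence, we find a closed Riemannian manifold $N$ and $2$-bi-Lipschitz diffeomorphisms $\psi_i:(M_i,\tilde g_i)\to N$. These maps are $2L$-bi-Lipschitz with respect to the original metrics. By Arzel\`a--Ascoli they subconverge to a $2L$-bi-Lipschitz homeomorphism $\psi:Y\to N$. The maps $\psi^{-1}\circ\psi_i$ are then $4L^2$-bi-Lipschitz homeomorphisms whose additive distortion tends to zero. The initial subsequence was arbitrary, so such maps exist for all large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
By Bishop--Gromov, every ball in $(M,g_0)$ has volume ratio at least $v$. Let $g(t)$, $t\geq0$, be the flow of Theorem \ref{exist}(c). Each rescaling $\lambda^{-2}g(\lambda^2t)$ satisfies the hypotheses of Theorem \ref{gauge} at every point, and the trajectories of $X$ are unchanged by rescaling, apart from their parametrisation. Fix $t$ and let $\lambda\to\infty$. We find that $\tilde g(t):=\Phi_t^*g(t)$ is defined on $M$ for all $t\geq0$, and that
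\begin{equation}
\label{alltime}
e^{-2C(1-v)}g_0\leq\tilde g(t)\leq e^{2C(1-v)}g_0 .
\end{equation}

Put $S:=\partial_t\tilde g=\Phi_t^*(\mathcal L_Xg-2\Ric)$. By \eqref{Xbounds} and Shi's estimates, $|\tilde\nabla^lS|\leq C_lt^{-1-l/2}$. Let $D$ be the connection of $\tilde g(1)$, and put $\Gamma:=\tilde\nabla-D$. Then $\partial_t\Gamma$ is a linear combination of contractions of $\tilde\nabla S$. So $\partial_tD^k\Gamma$ is a sum of terms, each of which has one factor $\tilde\nabla^lS$ with $l\geq1$ and, apart from the metric, only further factors $D^j\Gamma$ with $j<k$.

By induction on $k$, using \eqref{alltime}, we get $|\partial_tD^k\Gamma|\leq C_kt^{-3/2}$ for $t\geq1$. Thus each $D^k\Gamma$ is bounded uniformly for $t\geq1$, and hence so is each $D^k\tilde g$.

Along a sequence $t_j\to\infty$, the metrics $\tilde g(t_j)$ therefore converge smoothly on compact sets to a metric $g_\infty$. This metric satisfies \eqref{alltime}, so it is complete and has Euclidean volume growth. It is flat, because $|\Rm|_{\tilde g(t)}\leq c_0/t$. Hence $(M,g_\infty)$ is isometric to $\R^n$, and any such isometry is the required diffeomorphism.
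\end{proof}

\section{The Hessian of the distance function -- proof of Lemma \ref{initial}}
\label{hessian}

Only the metric $g:=g(0)$ appears in this section. The function $d^2$ is smooth near $p$ and locally semiconcave on $B_0(p,5)$. So
$$N:=\nabla^2(d^2)-2g$$
is a tensor-valued Radon measure. Its singular part is negative semidefinite. Its absolutely continuous part is given by the classical Hessian away from the cut locus, which is a closed null set.

\medskip
{\bf Claim:} As measures, $|N|\leq\sqrt n\,\big(2n-\Delta d^2+nd^2\big)$.

\medskip
For the singular part this follows from semidefiniteness. Away from $p$ and the cut locus we use the standard comparison argument for intermediate Ricci curvature, cf.\ \cite{Wu}. Let $e_1,e_2$ be parallel orthonormal fields along a minimising geodesic from $p$, both orthogonal to it. Put $a:=\nabla^2d(e_1,e_1)+\nabla^2d(e_2,e_2)$. The Riccati equation and $\Ric_2\geq-2$ give $a'\leq2-a^2/2$. Hence $a\leq2\coth d$.

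The tensor $N$ annihilates $\nabla d$. Write its other eigenvalues as $2\mu_i+d^2$, with $\mu_1\geq\dots\geq\mu_{n-1}$. The bound on $a$ gives
$$\mu_1+\mu_2\leq2(d\coth d-1)-d^2\leq0 .$$
It follows that $\mu_i\leq0$ for $i\geq2$, and that $|\mu_i|\leq|\mu_{n-1}|$ for every $i$. Because $n-1\geq3$, we deduce that
$$-\sum_i\mu_i=-(\mu_1+\mu_2)+\sum_{i\geq3}|\mu_i|\geq\max_i|\mu_i| .$$
So each eigenvalue of $N$ has absolute value at most $-2\sum_i\mu_i+d^2=-\tr N+nd^2$. This proves the claim.

\medskip
We next compare the right-hand side of the claim with a volume ratio. Define
$$\Theta(r):=r^{-n}\int\chi(d)e^{-d/r}\,dV_0 .$$
We integrate by parts against the Lipschitz function $\chi(d)e^{-d/r}$ and use $\chi'\leq0$. This gives
$$\int\chi(d)e^{-d/r}\,(2n-\Delta d^2)\leq2\int\chi(d)e^{-d/r}\Big(n-\frac dr\Big)dV_0=-2r^{n+1}\Theta'(r).$$
For $r\leq1$, Bishop--Gromov gives $\int\chi(d)e^{-d/r}d^2\,dV_0\leq Cr^{n+2}$. Now set
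$$W:=\chi(d)\int_0^{\sqrt\tau}r^{-n-1}e^{-d/r}\,dr .$$
By the claim and Tonelli's theorem,
$$\int W\,|N|\leq C\big(\Theta(0+)-\Theta(\sqrt\tau)+\tau\big).$$
Here $\Theta(0+)=\int_{\R^n}e^{-|x|}\,dx=n!\,\omega_n$. By the definition of $v$, we also have
$$\Theta(r)\geq r^{-n-1}\int_0^1\VolB_g(p,s)e^{-s/r}\,ds\geq v\,\omega_n\int_0^{1/r}s^ne^{-s}\,ds\geq v\,n!\,\omega_n-Cr^2 .$$
Therefore
\begin{equation}
\label{Wbound}
\int W\,|N|\leq C(1-v+\tau).
\end{equation}

It remains to smooth $d^2$. We leave it unchanged on a small neighbourhood of $p$. Elsewhere we mollify it in finitely many charts, using a partition of unity $\{\psi_a\}$. This produces smooth functions $f_j$ that converge to $d^2$ uniformly and in $W^{1,1}$ on $B_0(p,3)$. Up to an error that tends to zero in $L^1$, the tensor $\nabla^2f_j-2g$ is the sum of the corresponding mollifications of the measures $\psi_aN$. The metric is continuous, and $W$ is continuous away from $p$. So convexity of the norm gives
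$$\limsup_{j\to\infty}\int W\,|\nabla^2f_j-2g|\,dV_0\leq\int W\,|N| .$$

Multiply $f_j$ by a smooth cut-off that takes values in $[0,1]$, equals $1$ on $B_0(p,\frac52)$ and has compact support in $B_0(p,3)$. This does not change $f_j$ near the support of $W$. For large $j$, the resulting function $f$ is admissible and satisfies
$$\int_0^{\sqrt\tau}m_f(r)\,\frac{dr}r=\int W\,|\nabla^2f-2g|\,dV_0\leq\int W\,|N|+\tau .$$
With \eqref{Wbound}, this proves Lemma \ref{initial}. \qed

\end{document}
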